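# Semistability of groups acting on cube complexes, and of all finitely presented Kazhdan groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Semistability at infinity is the condition that makes the fundamental group at an end of a finitely presented group independent of the base ray. It is a long-standing question whether every finitely presented group is semistable, and by [12] the question reduces to one-ended groups. The answer is yes for groups with an infinite, finitely generated normal subgroup of infinite index [11], for hyperbolic groups [3, 4, 20], and for many other classes surveyed in [14].

The property has a cohomological consequence: if $G$ is semistable, then $H^2(G;\mathbb ZG)$ is free abelian [10]. This too is open for finitely presented groups in general.

Let $G$ act freely and cocompactly on a simply connected complex $\overline X$. Then $G$ is *semistable at infinity* if proper rays in $\overline X$ converging to the same end are always properly homotopic. We call a finitely generated subgroup $A$ *semistable in $G$* if proper rays in a Cayley graph of $A$ that converge to the same end of that graph have properly homotopic images in $\overline X$. Neither notion depends on the choices made. Relative notions of this kind are due to Mihalik (see [14]). If either $A$ or $G$ is finitely presented and semistable, then $A$ is semistable in $G$.

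Two earlier theorems are closest to ours. Mihalik and Tschantz [16, 17] proved that an amalgamated product or HNN-extension of finitely presented semistable groups over a finitely generated subgroup is semistable. Shepherd [19] proved semistability for groups acting properly and cocompactly on CAT(0) cube complexes. The first result allows infinite stabilizers but requires a tree. The second allows any dimension but requires finite stabilizers. Our main result removes both restrictions and gives a necessary and sufficient condition.

**Theorem 1.** *Let $G$ act on a CAT(0) cube complex with finitely many orbits of cubes, finitely presented vertex stabilizers, and finitely generated edge stabilizers. Then $G$ is finitely presented, and it is semistable at infinity if and only if every vertex stabilizer is semistable in $G$. In particular, $G$ is semistable at infinity if its vertex stabilizers are.*

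The complex need not be locally finite, and nothing is assumed about the stabilizers of higher-dimensional cubes. Even for trees the hypothesis is weaker than that of [16, 17]: it is enough, for example, that each vertex group lie in some finitely presented semistable subgroup of $G$. (A different weakening, using edge groups of finite index, appears in [13].) The proof also gives a cohomological version.

**Corollary 2.** *Let $G$ act as in Theorem 1. If $H^2(G_v;\mathbb ZG_v)$ is free abelian for every vertex stabilizer $G_v$, then $H^2(G;\mathbb ZG)$ is free abelian.*

Groups with Kazhdan's property (T) fix a point in every such action, so Theorem 1 says nothing about them. The criterion behind its proof nevertheless handles them all, and so supplies a new class of vertex groups.

**Theorem 3.** *All finitely presented groups with property (T) are semistable at infinity.*

By [10] we obtain the following.

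**Corollary 4.** *If $G$ is finitely presented and has property (T), then $H^2(G;\mathbb ZG)$ is free abelian.*

These results fall short of the general question, which we do not settle. In particular, we do not settle it for CAT(0) groups, or for finitely presented ascending HNN-extensions of finitely generated groups.

## 2. Outline of proofs

We replace homotopies of rays by sections of covering spaces. Consider covers of the Cayley graph in which short loops lift to loops except near a finite set $C$, and which have a section near infinity. A one-ended group is semistable if all these sections extend to the complement of one finite set, depending only on $C$ (§3).

For Theorem 1, we cover the Cayley graph by finitely many vertex spaces together with halfspaces over which the cover is trivial. The ends of each piece can be separated by sets of bounded size (§4). We then compare the section at infinity with a reference section (§5). The set where they agree is determined, up to a cut of the whole graph, by finitely many bits of data. In a one-ended graph this leaves finitely many possibilities, which gives the required uniformity.

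The use of accessibility to control the ends of halfspaces comes from [16, 17]; statement (2) below replaces the forbidden configuration of [16, Figure 1]. Accessibility is also used in [19] and [15] to modify an action until its halfspaces are one-ended. We leave the action unchanged.

For Theorem 3, we choose a partial section with least coboundary, in the spirit of the isolating cuts of [6]. Ozawa's sum-of-squares identity [18] holds in the cover up to a bounded error. A large coboundary could therefore be reduced by averaging and then rounding (§7). The closest precedent is the theorem of Bader and Sauer [1] that property (T) gives integral coboundary expansion in finite covers.

## 3. Covers and tame ends

Let $X$ be the Cayley graph of a finitely presented group $G$ for a finite symmetric generating set $S\not\ni1$, with word metric $d$. Choose $r$ so that filling all loops of length at most $r$ gives a simply connected complex $\overline X$. We write $N_m(\cdot)$ for $m$-neighborhoods, and *far out* means outside some finite set.

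A *cut* of a connected subgraph $W$ is a set of vertices with finite coboundary in $W$. We regard it as an induced subgraph of $W$; it has finitely many components. Modulo finite sets, cuts correspond to clopen subsets of the compact space $\mathcal E(W)$ of ends. A *neighborhood* of an end is a cut containing it.

Let $C\subset G$ be finite. A *$C$-pair*, or simply a *pair*, $(Y,s)$ consists of:

- a covering of graphs $Y\to X$ in which all lifts of loops of length at most $r$ missing $C$ are loops;
- a section $s$ over $X-E$, for some finite set $E$.

We say $Y$ is *trivial over* a subgraph if all lifts of loops in that subgraph are loops. Sections over a connected graph agree everywhere or nowhere. An object is *uniform* if it does not depend on the pair. Since $\overline X$ is simply connected and cocompact:

**(1)** *For each $m$, every pair is trivial over every $m$-ball lying at a sufficiently large uniform distance from $C$.*

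An end $\eta$ of $W$ is *tame* if, for every $C$, it has a uniform neighborhood over which each $C$-pair has a section agreeing with $s$ near $\eta$. We call $W$ tame if all its ends are.

**Lemma 5.** (a) *If all proper rays in $W$ converging to $\eta$ are properly homotopic in $\overline X$, then $\eta$ is tame.*

(b) *If $X$ is one-ended and tame, then $G$ is semistable at infinity.*

*Proof.* Let $\overline X_C$ be $X$ together with the 2-cells that miss $C$. The cover in a $C$-pair extends over $\overline X_C$.

(a) Suppose tameness fails for $C$, and fix a proper ray $\alpha$ in $W$ converging to $\eta$. We can inductively choose $t_1<t_2<\cdots$, pairs $(Y_i,s_i)$, and loops $\gamma_i$ in $W$ based at $\alpha(t_i)$ and converging to $\eta$, with two properties. First, $\gamma_i$ does not lift to a loop on the lift of $\alpha$ that eventually follows $s_i$. Second, $s_i$ is defined on $\alpha[t_{i+1},\infty)$ and on every $\gamma_j$ with $j>i$.

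For $I\subset\mathbb N$, let $\alpha_I$ be $\alpha$ with the loops $\gamma_i$, $i\in I$, inserted. For a pair, let $y_I$ be the initial point of the lift of $\alpha_I$ that eventually follows $s$. A proper homotopy from $\alpha$ to $\alpha_I$ eventually lies in $\overline X_C$. It therefore gives an edge loop $\lambda_I$ at $\alpha(0)$ that transports $y_\varnothing$ to $y_I$ for every pair.

There are only countably many edge loops, so $\lambda_I=\lambda_J$ for some $I\ne J$. But if $i$ is the least index at which $I$ and $J$ differ, then $y_I\neq y_J$ for $(Y_i,s_i)$. This is a contradiction.

(b) Given $C$, let $X-D$ be the neighborhood provided by tameness, with $D\supset C$ and $X-D$ connected. Let $E\supset D$ be finite with $X-E$ connected. The cover of $\overline X_C$ corresponding to the image of $\pi_1(X-E)$ has a section over $X-E$, and this extends over $X-D$. Hence $\pi_1(X-D)$ and $\pi_1(X-E)$ have the same image in $\pi_1(\overline X_C)$.

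Now $\overline X_C$ is obtained from the full subcomplex on $G-C$ by adding only vertices and edges. So the two images already agree in the fundamental group of that subcomplex. This is the Mittag-Leffler condition, which is equivalent to semistability [11], [9, §16.1]. ∎

## 4. Vertex spaces and halfspaces

Let $G$ act on the cube complex $Q$ as in Theorem 1, and let $G_\sigma$ be the pointwise stabilizer of a cube $\sigma$. We use the standard facts that finite sets have finite convex hulls, and that finitely many pairwise intersecting convex subcomplexes have a common vertex (Helly's property). Halfspaces are regarded as convex subcomplexes, and $U^*$ is the halfspace opposite $U$.

Fix a finite convex subcomplex $K$ containing a cube from every orbit. The set $\{g:\sigma\subset gK\}$ is a nonempty finite union of cosets $G_\sigma g$. Let $X(\sigma)$ be the subgraph of $X$ that it induces.

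Vertex and edge stabilizers are finitely generated. We can therefore choose $S$, consisting of elements $a$ with $K\cap aK\neq\varnothing$, so that $X(\sigma)$ is connected whenever $\sigma$ is a vertex or an edge. Vertex stabilizers are finitely presented, so we can choose $r$ such that each $X(v)$ becomes simply connected when its loops of length at most $r$ are filled.

For a subcomplex $L$ and a set $F$ of edges of $Q$, put
$$X(L)=\bigcup_{v\in L}X(v),\qquad X[F]=\bigcup_{e\in F}X(e).$$
(The notation $X(\sigma)$ for a single cube keeps its earlier meaning.) Thus a vertex $g$ lies in $X(L)$ when $gK$ meets $L$, and an edge $gg'$ does when $gK\cap g'K$ meets $L$. In particular $X(Q)=X$.

Call $F$ *linked* if $X[F\cap L]$ is connected or empty for every convex $L$. Since $X(\sigma)\neq\varnothing$ for all $\sigma$, the following sets are linked:

- the edges at a vertex of a single cube;
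- the edges joining a convex subcomplex to a halfspace disjoint from it.

Let $K^m$ be the convex hull of $N_m(1)K$.

**Lemma 6.** *Let $L$ and $L'$ be convex.*

(a) *$X(L)$ is connected, and a cover of it that is trivial over each $X(v)$, $v\in L$, is trivial. If $L$ meets $L'$, then $X(L)\cap X(L')=X(L\cap L')$.*

(b) *For each $m$ there is $m'$, independent of $L$ and $F$, with the following properties. If $g\in X(L)$ and a cube $\sigma\subset gK^m$ meets $L$, then $g$ is joined to $X(\sigma)$ by a path of length at most $m'$ in $X(L)$. If $W=X(L)$, or $W=X[F]$ with $F$ linked, then vertices of $W$ at distance at most $m$ are joined in $W$ by a path of length at most $m'$.*

*Proof.* (a) For an edge $e=vw$, the connected graph $X(e)$ joins $X(v)$ to $X(w)$ and matches the sections over them. These matchings compose to the identity around a square $\sigma$, because $X(\sigma)\ne\varnothing$. As $L$ is simply connected, a section over one $X(v)$ extends to a matching family over all $v\in L$. Its members agree at each vertex $g$, because $gK\cap L$ is connected. The last assertion is Helly's property.

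(b) Intersect $L$ or $F$ with $gK^m$, where $g$ is the given vertex. The resulting graph is connected and still contains the objects to be joined. Up to translation there are finitely many such configurations. ∎

Part (a) with $L=Q$ shows that $S$ generates $G$ and that $\overline X$ is simply connected. So $G$ is finitely presented.

For a halfspace $U$, put $\Gamma_U=X(U)\cap X(U^*)$. This is $X[F]$ for the set $F$ of edges crossing the hyperplane. It is connected and cocompact under the stabilizer of $U$. Every edge of $X$ at a vertex of $X(U)-\Gamma_U$ lies in $X(U)$.

We use Dunwoody's theorem [8] in two forms. A finitely presented group acts cocompactly on a tree with finite edge stabilizers and vertex stabilizers with at most one end; we call this a *Dunwoody tree*. Also, there is no infinite sequence starting at a finitely presented group in which each term is a vertex group of a nontrivial finite splitting of its predecessor over finite subgroups (see [19, Theorem 2.23]).

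Suppose a group acts on trees $T_1,T_2,\dots$ with finite edge stabilizers, each $T_n$ being an equivariant collapse of $T_{n+1}$. Call a subgroup *fixed* if it fixes a point in every $T_n$. An infinite subgroup fixes at most one point of each $T_n$.

**Lemma 7.** *Let $J\le G$ act on such a sequence of trees. Suppose that*
$$J=(P_1*\cdots*P_p*\Phi)/\langle\!\langle R\rangle\!\rangle,$$
*where the $P_i\le J$ are fixed, $\Phi$ is free of finite rank, and $R$ is finite. Then for large $n$ all vertex stabilizers of $T_n$ are fixed.*

We then say that $J$ is *finitely presented relative to fixed subgroups*. In our applications $J$ is finitely generated.

*Proof.* If $J$ is finitely presented, each $T_n$ has finitely many orbits of vertices with infinite stabilizer. The conclusion then follows from König's lemma and the second form of Dunwoody's theorem.

In general, finite $P_i$ can be absorbed into $\Phi$ and $R$, so assume each $P_i$ is infinite. Amalgamate a copy $G_i$ of $G$ to $J$ along each $P_i$. The resulting group
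$$\widehat J=(G_1*\cdots*G_p*\Phi)/\langle\!\langle R\rangle\!\rangle$$
is finitely presented. In its Bass–Serre tree, replace each vertex of type $J$ by a copy of $T_n$. Attach the edges of type $P_i$ at the unique points they fix, and then collapse those edges. This gives a sequence of $\widehat J$-trees of the same kind, containing the $T_n$. Apply the first case to it. ∎

**Lemma 8.** *There is $k$ such that any two ends of any $X(v)$ are separated by a $k$-ball of $X$. If $G$ is one-ended, $k$ can be chosen so that any two ends of any $X(U)$ are separated by a $k$-ball centered on $\Gamma_U$.*

*Proof.* The edges of a Dunwoody tree $T_v$ for $G_v$ give finitely many orbits of cuts of $X(v)$, and these separate its ends. This proves the first statement.

There are finitely many orbits of halfspaces, so fix one, $U$. Put $W=X(U)$ and $\Gamma=\Gamma_U$, and let $H$ be the stabilizer of $U$.

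A cut is *tight* if it and its complement are connected. By [7, Theorem II.2.20], there are $H$-invariant nested families $\mathcal N_1\subset\mathcal N_2\subset\cdots$ of tight cuts of $W$ whose union generates the Boolean algebra of cuts. The members of $\mathcal N_n$ have at most $n$ coboundary edges. An edge lies in the coboundary of only finitely many tight cuts of a given size [21].

Discard the finite and cofinite cuts. Each remaining cut has a coboundary edge in $\Gamma$, since otherwise the side missing $\Gamma$ would be an infinite cut of $X$ with infinite complement. Thus $\mathcal N_n$ has finitely many $H$-orbits, with finite stabilizers. Its structure tree $T_n$ is a collapse of $T_{n+1}$. The members of $\mathcal N_n$ are the preimages of half-trees under an equivariant map from the vertices of $W$ to $T_n$.

*Step 1: $H$ is finitely presented relative to fixed subgroups.* Let $e$ be an edge crossing the hyperplane, with endpoint $v\in U$. The action of $G_e$ on $T_v$ expresses $G_e$ as a finite graph of groups with finite edge groups. Its vertex groups are finitely generated, and each is finite or lies in a one-ended subgroup $V\le G_v$.

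An orbit of $V$ in $X(v)\subset W$ converges to one end of $W$. So these vertex groups contain no element that is hyperbolic on some $T_n$, and they are therefore fixed. Hence $G_e$ is finitely presented relative to fixed subgroups. By Lemma 7, each infinite fixed subgroup of $G_e$ lies in a finitely generated fixed subgroup of $G_e$.

Let $q$ be a square spanned at $v$ by $e$ and $e'$, so that $G_q=G_e\cap G_{e'}$. Choose intersecting subtrees of $T_v$ on which $G_e$ and $G_{e'}$ act cocompactly. Write an edge of their intersection as $a\varepsilon=b\varepsilon'$, where $a\in G_e$, $b\in G_{e'}$, and $\varepsilon,\varepsilon'$ come from finite sets of orbit representatives. There are finitely many possible triples $(\varepsilon,\varepsilon',b^{-1}a)$, and the triple determines the $G_q$-orbit of the edge. So $G_q$ acts cocompactly on the intersection. It is therefore generated by finitely many elements and finitely many infinite fixed subgroups.

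The group $H$ acts cocompactly on the hyperplane, which is simply connected. By Brown's theorem [5], $H$ is a quotient of the free product of finitely many groups $G_e$ and a finitely generated free group. Apart from finitely many, the relations have the form $txt^{-1}=x'$. Here $x$ runs through generators of one of finitely many groups $G_q\le G_e$, and $x'$ is the corresponding element of some $G_{e''}$.

Let $P_0$ be one of the infinite fixed subgroups generating $G_q$. Choose finitely generated fixed subgroups with $P_0\le P_1\le G_e$ and $tP_0t^{-1}\le P_2\le G_{e''}$. The group $P=\langle P_1,t^{-1}P_2t\rangle$ is fixed, because the two generating subgroups share the infinite group $P_0$. Adjoin $P$ as a free factor, with finitely many relations identifying the generators of $P_1$ and $t^{-1}P_2t$ with their images in $P$. The group presented is still $H$, and the relations for $x\in P_0$ become redundant. Doing this for each $P_0$ completes Step 1.

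*Step 2: one family $\mathcal N_n$ suffices.* By Lemma 7, choose $n$ so that the vertex stabilizers of $T_n$ are fixed. Let $\varepsilon$ be an edge of $T_m$, $m>n$, lying in the subtree $T'$ that collapses to a vertex $u$ of $T_n$. The stabilizer of $u$ fixes a point of $T'$. Let $T''$ be the side of $\varepsilon$ in $T'$ away from that point.

An element of $H$ carrying a vertex of $T''$ into $T''$ stabilizes $\varepsilon$, so there are only finitely many such elements. By cocompactness, $T''$ meets finitely many edges of $T_m$, and its preimage in $W$ meets $\Gamma$ in a finite set. This preimage is then a cut of $X$ with infinite complement, so it is finite. Thus the cut given by $\varepsilon$ is, up to a finite set, a finite union of members of $\mathcal N_n$.

It follows that $\mathcal N_n$ separates all ends of $W$. Its coboundaries have bounded diameter and meet $\Gamma$. ∎

A *branch* of $W=X(v)$ or $W=X(U)$ is a component $\beta$ of $W-B$, where $B$ is a ball as in Lemma 8. The ball is part of the data, and we put $\overline\beta=\beta\cup B$.

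**(2)** *For any finite set $D$, all but finitely many ends of $W$ lie in branches with $\overline\beta\cap D=\varnothing$.*

To see this, enlarge $D$ so that $D\cap W$ is connected. A ball separating two ends that lie in no such branch must meet $D$. So the finite set $N_{2k}(D)$ separates all such ends from one another.

## 5. Gluing

In this section we assume that every $X(v)$ is tame.

**Lemma 9.** *If $L$ is finite and convex, then $X(L)$ is tame.*

*Proof.* Order the vertices of $L$ by distance from a vertex $o\in L$. Let $W=X(v)$, and let $Z$ be the union of the $X(u)$ with $u$ preceding $v$. Assuming that $Z$ is tame, we prove that $Z\cup W$ is.

Let $F$ be the set of edges at $v$ pointing toward $o$. These span a cube, so $F$ is linked. A convex set containing $v$ and an earlier vertex $u$ contains the median of $o,u,v$, and hence an edge of $F$. Thus $\Gamma=Z\cap W$ equals $X[F]$.

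We first note a property of branches. Let $D\supset C$ be finite, and let $\beta$ be a branch of $W$ with $\overline\beta$ sufficiently distant from $D$.

**(3)** *The set $\Gamma\cap\beta$ lies in a connected subgraph $\Gamma_\beta$ of $\Gamma-D$ such that every pair is trivial over $\beta\cup\Gamma_\beta$.*

Indeed, by Lemma 6(b) there is a concentric ball $B'\supset N_r(B)$ of bounded radius such that $\Gamma\cap\beta$ lies in one component $\Gamma_\beta$ of $\Gamma\cap(\beta\cup B')$. By (1), $Y$ is trivial over $B'$. Form a cover of $W$ by keeping $Y$ over $W\cap(\beta\cup B')$ and extending the trivialization over $B'$ to a product over $W-\beta$. Each loop of length at most $r$ lies in one of these two pieces, so its lifts are loops. The new cover is therefore trivial, which proves (3).

Fix $C$ and an end $\xi$ of $Z\cup W$. Let $\xi_Z\subset\mathcal E(Z)$ and $\xi_W\subset\mathcal E(W)$ be its compact preimages. If $\xi_Z$ is empty, then $\xi$ has a neighborhood in $W-Z$ and is tame.

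Otherwise let $\eta\in\xi_Z$. Tameness gives a uniform neighborhood $N$ of $\eta$, which we take to be a component of $Z-D$ with $D\supset C$. For each pair it gives a section $\rho$ over $N$. Let $\Omega$ be the clopen set of ends in $N$ near which $\rho=s$.

*We claim that $\Omega\cap\xi_Z$ takes only finitely many values.* Pull $\Omega$ back to $\mathcal E(\Gamma)$ and consider the fibers of $\mathcal E(\Gamma)\to\mathcal E(W)$. By (2), outside a uniform finite set each end $\theta$ of $W$ lies in a branch satisfying (3). The germ of $s$ at $\theta$ then extends over $\beta\cup\Gamma_\beta$, and $\Gamma_\beta$ either lies in $N$ or misses it. So $\Omega$ is constant on the fiber over $\theta$.

For each remaining $\theta$, tameness of $W$ gives a uniform neighborhood $N_\theta$ and a section $\rho_\theta$. Record on which of the finitely many components of $N\cap N_\theta$ we have $\rho=\rho_\theta$. This record determines $\Omega$ on the fiber over $\theta$.

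If two pairs have the same records, the symmetric difference $\Omega\mathbin\triangle\Omega'$ is constant on every fiber. Its pullback is therefore also the pullback of a clopen subset of $\mathcal E(W)$. The two corresponding cuts agree far out on $\Gamma$, so they combine to a cut of $Z\cup W$. Hence $\Omega\mathbin\triangle\Omega'$ is constant on $\xi_Z$. It omits $\eta$, so it misses $\xi_Z$. This proves the claim.

Consequently $\eta$ has a smaller uniform neighborhood in which $\rho=s$ near every end belonging to $\xi_Z$. Cover $\xi_Z$ by finitely many of these. Make them disjoint, and delete a finite set to make them nonadjacent. We obtain a uniform cut $O\supset\xi_Z$ of $Z$ and, for each pair, a section $\rho$ over $O$ that equals $s$ near each end in $\xi_Z$.

Now let $\theta\in\xi_W$, with $N_\theta$ and $\rho_\theta$ given by tameness. We have $\rho=\rho_\theta$ on every component of $O\cap N_\theta$ that contains an end of $\Gamma$ over $\theta$. By compactness we can shrink $N_\theta$ uniformly until $N_\theta\cap\Gamma$ lies in the union of those components. As before, finitely many such neighborhoods give a uniform cut $O'\supset\xi_W$ of $W$, carrying a section that equals $\rho$ on $O'\cap\Gamma$.

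Finally, choose a neighborhood of $\xi$ whose intersections with $Z$ and $W$ lie in $O$ and $O'$. The two sections combine over it, and the result equals $s$ near $\xi$. ∎

For the rest of this section $G$ is one-ended and $C$ is finite and nonempty. Let $K_0$ be the convex hull of $CK$, and put $Z=X(K_0)$. The letters $U,U'$ now denote *outer* halfspaces, meaning those that miss $K_0$ but contain a vertex adjacent to it. Put $A_U=Z\cap X(U)$. The *depth* of $g$ in $U$ is $d(g,X(U^*))$, so positive depth means $gK\subset U$. We use three facts.

(i) $X(U)$ misses $C$, so every pair is trivial over it by Lemma 6(a). We call sections over $X(U)$ *sheets*. A finite set meets only finitely many $X(U)$.

(ii) A convex subcomplex that meets $K_0$ and contains $w\in U\cap U'$ also contains the vertex of $K_0$ nearest to $w$. It then contains the edge (if $U=U'$) or square at that vertex crossed by the hyperplanes of $U$ and $U'$. Hence $A_U=X[F]$ for the linked set $F$ of edges from $K_0$ to $U$. Also, if $U\cap U'\ne\varnothing$, then $X(U\cap U')$ meets $Z$. By Lemma 6(b), each of its vertices within $m$ of $Z$ is joined to $Z$ in $X(U\cap U')$ by a path of length at most $m'$.

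(iii) A convex subcomplex missing $K_0$ lies in an outer halfspace. So, by Lemma 6(b), a vertex of depth at most $m$ in every $U$ is within $m'$ of $Z$.

Take $m'$ from Lemma 6(b) for $m=k+3$. By (iii), choose $\ell$ so that every vertex farther than $\ell$ from $Z$ has depth greater than $m'+k+3$ in some $U$. Call a branch of $X(U)$ *remote* if $d(\overline\beta,Z)>\ell$.

**Lemma 10.** *If $d(g,Z)>\ell$, there is $U$ such that $g$ has depth at least $k+3$ in $U$ and lies in no remote branch of $X(U)$.*

*Proof.* Suppose not. Among all remote branches containing $g$, choose $\beta\subset X(U)$ with $d(\beta,Z)$ least. The center of its ball $B$ has depth greater than $m'+k+3$ in some $U'$. That center lies on $\Gamma_U$, so $U'\ne U$.

We show that every $y\in\beta$ has depth at least $k+3$ in $U'$. The edges from $K_0$ to $U$ lie in $U'^*$, so $X(U\cap U'^*)$ meets $Z$. If $y$ has smaller depth, then $yK^m$ meets $U\cap U'^*$ by Helly's property. So a path of length at most $m'$ in $X(U)$ joins $y$ to $X(U\cap U'^*)$. Continue it in the latter graph to $Z$. The whole path has depth at most $m'$ in $U'$, and it must meet $B$ in order to leave $\beta$. This contradicts the depth of the center of $B$.

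By our supposition, some remote branch $\beta'$ of $X(U')$ contains $g$. Its ball has depth at most $k$ in $U'$, so $N_1(\beta)\subset\beta'$. Thus $d(\beta',Z)<d(\beta,Z)$, a contradiction. ∎

### Extending a section from $Z$

Let $D\supset C$ be finite, and call $U$ *special* if $X(U)$ meets $D$. We require that $A_U$ meet $D$ for each special $U$; this can always be arranged by adding finitely many vertices of $Z$ to $D$. Let $N$ be a union of components of $Z-D$. Suppose that for each pair we are given a section $\rho$ over $N$.

Choose $\ell_1\ge\ell+1$ to be a path bound in (ii) for $m=\ell+1$. Choose $\ell_2\ge\ell_1$ to be one for $m=\ell_1+2k$. Let $M$ be large enough, in terms of these constants, for the uses of (1) and Lemma 6(b) below.

There are two kinds of *charts*, each with a *shadow* in $Z$.

- If $U$ is not special, $X(U)$ is a chart, with shadow $A_U$.
- If $U$ is special, each nonremote branch $\beta$ of $X(U)$ with $d(\overline\beta,D)>M$ is a chart, with shadow $A_U\cap(\beta\cup N_{\ell_2}(B))$.

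In the second case $d(B,Z)\le\ell_1$. Indeed, if $B$ is not within $\ell$ of $Z$, then some vertex of $\beta$ is. Join that vertex to $A_U$ by a path of length at most $\ell_1$ in $X(U)$, and continue in $A_U$ to $D$. This path meets $B$.

By (ii) the shadow is therefore nonempty. Each of its vertices in $\beta$ is joined to $B$ in $A_U\cap\overline\beta$, and its vertices near $B$ are joined by short paths in $A_U$. So every shadow lies in one component of $A_U-D$. If that component lies in $N$, the *reference sheet* of the chart is the sheet agreeing with $\rho$ on it.

Call a vertex $g$ *charted* if $d(g,D)>M$ and at least one of the following holds.

- $d(g,Z)\le\ell+1$. Choose a path of length at most $\ell_1$ from $g$ to some $z\in Z$. If $z\in N$, let $t(g)$ be the transport of $\rho(z)$ to $g$ along it.
- $g$ lies in a chart of some $X(U)$ and has positive depth in $U$. If the shadow lies in $N$, let $t(g)$ be the value of the reference sheet.

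If the relevant point or shadow is outside $N$, leave $t(g)$ undefined.

*These prescriptions are consistent.* In the first case, two choices of $z$ are joined by a short path in $Z-D$, and (1) applies. If both cases hold, choose the path in $X(U)$. It stays in the chart or meets its ball, so it ends in the shadow.

It remains to compare charts $\beta\subset X(U)$ and $\beta'\subset X(U')$. Since $gK\subset U\cap U'$, there is a path from $g$ to $Z$ in $X(U\cap U')$. If it stays in $\beta\cap\beta'$, it ends in both shadows. Otherwise its first vertex outside $\beta\cap\beta'$ lies in one of the two balls, and so is within $\ell_1+2k$ of $Z$. Replace the rest of the path by a path of length at most $\ell_2$ to $Z$ in $X(U\cap U')$. Again it ends in both shadows. Thus both shadows lie in $N$ or neither does. If they do, the reference sheets agree on the connected graph $X(U\cap U')$.

For special $U$, let $\Sigma_U$ be the set of vertices of positive depth in $U$ that lie in no branch of $X(U)$ with $d(\overline\beta,D)>M$. By (2), $\Sigma_U$ accumulates at a finite set $\Xi_U$ of ends of $X(U)$. Fix a finite set separating these ends. Outside a uniform finite set, each $g\in\Sigma_U$ lies in the same complementary component as exactly one end $\eta_U(g)\in\Xi_U$.

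Let $s_\eta$ be the sheet agreeing with $s$ near $\eta$, and put $s_U(g)=s_{\eta_U(g)}(g)$. Then $s_U$ is a section along the edges of $\Sigma_U$, and $s_U=s$ far out on $\Sigma_U$.

**(4)** *Outside a uniform finite set, each edge of $X$ is of one of two types:*

- *both endpoints are charted, and $t$ is either undefined at both or is a section along the edge;*
- *both endpoints lie in the same $\Sigma_U$.*

An edge with an endpoint within $\ell$ of $Z$ is of the first type. For any other edge $gg'$, apply Lemma 10 to $g$. The vertices $g,g'$ lie in the same branches of $X(U)$, and none of these is remote. So they lie in a common chart, or else both lie in $\Sigma_U$.

Over each special $X(U)$ we *mark* finitely many sheets. These are the $s_\eta$, labeled by $\eta\in\Xi_U$, and the sheets agreeing with $\rho$ on a component of $A_U-D$ inside $N$, labeled by that component. The *pattern* of a pair records which marked sheets over $X(U)$ and $X(U')$ agree on $X(U\cap U')$, for all special $U,U'$ that meet, including $U=U'$. There are finitely many patterns.

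**(5)** *For $g\in\Sigma_U$ with $t(g)$ and $s_U(g)$ defined, whether $t(g)=s_U(g)$ depends only on $g$ and the pattern.*

Indeed, $t(g)$ is the value of a marked sheet whose label does not depend on the pair. This is immediate if $g$ is within $\ell+1$ of $Z$ or lies in a chart of a special halfspace. Suppose instead that it lies in a nonspecial $X(U')$, with positive depth. The reference sheet agrees with $\rho$ at a vertex of $A_U\cap A_{U'}$. It therefore agrees on $X(U\cap U')$ with a marked sheet over $X(U)$.

**Lemma 11.** *Let $\Omega$ be the set of vertices at which $t$ and $s$ are both defined and equal. As the pair varies, $\Omega$ takes only finitely many values modulo finite sets.*

*Proof.* Let $\Omega$ and $\Omega'$ come from pairs with the same pattern. Far out, no edge of the first type in (4) is in the coboundary of either set. By (5), the two sets agree far out on each $\Sigma_U$. So $\Omega\mathbin\triangle\Omega'$ is a cut of $X$. Since $X$ is one-ended, it is finite or cofinite. ∎

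**Lemma 12.** *$X$ is tame.*

*Proof.* Let $\eta$ be an end of $Z$. By Lemma 9, we may choose $D$, $N$ and $\rho$ as above, with $N$ a neighborhood of $\eta$ and $\rho=s$ near $\eta$. Far out on $N$ we have $t=\rho$. So Lemma 11 gives a smaller uniform neighborhood of $\eta$ on which $\rho=s$ far out. By compactness of $\mathcal E(Z)$, there is a finite $D$ such that every pair has a section $\rho$ over $Z-D$ equal to $s$ far out. (If $Z$ is finite, take $D\supset Z$.)

Repeat the construction with $N=Z-D$, and choose finitely many pairs representing all values of $\Omega$ modulo finite sets. Enlarge $D$ so that, for each of these representatives, $s$ is defined on $X-D$ and equals $\rho$ on $Z-D$. A vertex charted for the new $D$ was charted for the old one, with the same value of $t$.

For the representatives we have $t=s$ at every such vertex, since it is joined to $Z$ or to its shadow by a path that misses $D$. Hence, for *every* pair, $t=s$ far out on the vertices charted for the new $D$. We now work with this $D$ and with $N=Z-D$.

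By (4), each uncharted vertex $g$ outside a uniform finite set lies in some $\Sigma_U$. Choose one such $U$, independently of the pair, and put $t(g)=s_U(g)$. Then $t=s$ far out on $X$.

Statement (5) still holds, because the new values of $t$ also come from marked sheets. So the set of $g\in\Sigma_U$ with $t(g)\ne s_U(g)$ depends only on the pattern. It is finite, since both sides equal $s(g)$ far out. Delete these sets for all special $U$ and all patterns that occur. By (4), $t$ is then a section outside a uniform finite set. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Finite presentability was shown after Lemma 6, and necessity is immediate. Suppose each $G_v$ is semistable in $G$. Then each $X(v)$ is tame by Lemma 5(a). If $G$ is one-ended, it is semistable by Lemmas 12 and 5(b).

In general, by [12] it suffices to treat each one-ended vertex stabilizer $G_1$ of a Dunwoody tree $T$ for $G$. An equivariant map $X\to T$ gives a connected, $G_1$-invariant, cocompact subgraph $X_1\subset X$. The components of $X-X_1$ have finite frontiers and fall into finitely many $G_1$-orbits. Let $Q_1$ be the convex hull of the sets $gK$, $g\in X_1$.

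We check that $G_1$ acts cocompactly on $Q_1$. Let $\sigma$ be a cube of $Q_1$. If $X(\sigma)$ meets $X_1$, then $\sigma\subset gK$ for some $g\in X_1$. Otherwise $X(\sigma)$ meets a component of $X-X_1$, with frontier $b$ say, and then $\sigma$ lies in the convex hull of $bK$. For if not, some halfspace $U$ meets $\sigma$ and misses $bK$. The connected graph $X(U)$ then misses $b$, and hence misses $X_1$. So $U$ misses $Q_1$, which is absurd.

The stabilizers $G_1\cap G_\sigma$ are vertex stabilizers for the action of $G_\sigma$ on $T$, whose edge stabilizers are finite. They are therefore finitely presented when $\sigma$ is a vertex, and finitely generated when $\sigma$ is an edge.

Finally, $G_1\cap G_v$ is semistable in $G_1$. Send each component of $X-X_1$ to a vertex of its frontier. This extends to a map from $\overline X$ to a simply connected cocompact $G_1$-complex with 1-skeleton $X_1$, carrying cells to uniformly bounded sets. Two rays in $G_1\cap G_v$ converging to the same end of that group are properly homotopic in $\overline X$, by hypothesis. The homotopy converges to the end of $X$ determined by $X_1$, so it meets each component of $X-X_1$ in a bounded set. Its image under our map is therefore proper. The one-ended case now applies to $G_1$. ∎

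*Proof of Corollary 2.* By [10], $H^2(G;\mathbb ZG)$ is free abelian if and only if the first homology groups of the complements of finite subcomplexes of $\overline X$ form a Mittag-Leffler system.

Restrict attention to pairs in which $Y$ is a principal bundle with discrete abelian structure group. Section 5 remains valid for this class of pairs. The Mittag-Leffler condition for $G_v$ shows that every such pair is trivial over $X(v)-D$, for a uniform $D$. So $X(v)$ is tame for these pairs, and if $G$ is one-ended then so is $X$. Now repeat the proof of Lemma 5(b), using the bundle with structure group $H_1(\overline X_C)/\operatorname{im}H_1(X-E)$. This gives the Mittag-Leffler condition for $G$.

For a finite graph of finitely presented groups $G_i$ with finite edge groups, the Mayer–Vietoris sequence gives
$$H^2(G;\mathbb ZG)\cong\bigoplus_i H^2(G_i;\mathbb ZG_i)\otimes_{\mathbb ZG_i}\mathbb ZG .$$
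Applied to $G_v$, this shows that the stabilizers $G_1\cap G_v$ above inherit the hypothesis. Applied to $G$, it reduces the corollary to the one-ended case. ∎

## 7. Kazhdan groups

Let $G$ be infinite, finitely presented, and have property (T). It fixes a point in every action on a tree [2], so it is one-ended by Stallings' theorem. Fix $C$.

Given a pair, call a set $A$ of vertices of $Y$ *admissible* if it meets each fiber at most once and differs from the image of $s$ by a finite set. Its coboundary $\delta A$ is finite. Choose an admissible $A$ for which $n=|\delta A|$ is least.

**Lemma 13.** *The number $n$ has a uniform bound.*

*Proof.* The group $\Phi$ of reduced words in $S$ acts on the vertices of $Y$ by path lifting. It acts on functions by $(uf)(y)=f(yu)$. Put $\Delta=\sum_{a\in S}(1-a)$.

Consider functions $f$ with values in $[0,1]$, with sum at most $1$ on each fiber, and with $f-1_A$ finitely supported. Write $\|\cdot\|$ for the $\ell^2$-norm, and $\|\nabla f\|^2$ for the sum of $(f(y)-f(y'))^2$ over the edges $yy'$ of $Y$. Define a linear functional on $\mathbb R\Phi$ by
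$$q\Big(\sum c_u u\Big)=-\tfrac12\sum c_u\|f-uf\|^2 .$$
Then $q(\Delta)=\|\nabla f\|^2$. Also $q(\zeta^*\zeta)=\|\zeta f\|^2$ whenever the coefficients of $\zeta$ sum to zero, where $*$ inverts group elements.

Ozawa's theorem [18] provides $\epsilon>0$ and finitely many $\zeta_i\in\mathbb RG$ with
$$\Delta^2-\epsilon\Delta=\sum\zeta_i^*\zeta_i .$$
The coefficients of each $\zeta_i$ necessarily sum to zero. Lift the $\zeta_i$ to $\mathbb R\Phi$. The difference of the two sides becomes a fixed linear combination of terms $u-u'$, where $u$ and $u'$ are equal in $G$.

For such a term, (1) shows that $yu=yu'$ unless $y$ lies over a uniform finite set $D_0$. Since $f$ has values in $[0,1]$ and fiber sums at most $1$, the numbers $\|f-uf\|^2$ and $\|f-u'f\|^2$ differ by at most $4|D_0|$. Hence there is a uniform constant $c$ with
$$\|\Delta f\|^2\ \ge\ \epsilon\|\nabla f\|^2-c. \tag{6}$$
In (6) we may assume $\epsilon\le1$.

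Put $\tau=1/(2|S|)$, $f_0=1_A$, and $f_{j+1}=f_j-\tau\Delta f_j$. Each $f_{j+1}$ is an average of translates of $f_j$, so it stays in our class. For finitely supported $h$ we have $\|\nabla h\|^2\le2|S|\,\|h\|^2$. Therefore
$$\|\nabla f_{j+1}\|^2=\|\nabla f_j\|^2-2\tau\|\Delta f_j\|^2+\tau^2\|\nabla\Delta f_j\|^2\le\|\nabla f_j\|^2-\tau\|\Delta f_j\|^2 .$$
Summing over $j$ gives $\sum_j\|f_{j+1}-f_j\|^2\le n$. Combining these inequalities with Cauchy–Schwarz and (6), and putting $\lambda=1-\tau\epsilon$, we get for every $J\ge1$
$$\|f_J-f_0\|^2\le Jn,\qquad \|\nabla f_J\|^2\le\lambda^Jn+c/\epsilon .$$

Let $h$ be $f_J$ truncated to the interval $[\frac12,\frac34]$. An edge on which $h$ is nonconstant either lies in $\delta A$ or has an endpoint where $|f_J-f_0|\ge\frac14$. There are at most $n+16|S|Jn\le17|S|Jn$ such edges.

For $\frac12<\theta<\frac34$ the set $\{f_J>\theta\}$ is admissible, so its coboundary has at least $n$ edges. Integrating over $\theta$ and applying Cauchy–Schwarz,
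$$\frac n4\le\sum_{yy'}|h(y)-h(y')|\le\sqrt{17|S|Jn}\,\sqrt{\lambda^Jn+c/\epsilon}.$$
Thus $n\le272|S|J(\lambda^Jn+c/\epsilon)$. Choose $J$ with $272|S|J\lambda^J\le\frac12$. Then $n\le544|S|Jc/\epsilon$. ∎

*Proof of Theorem 3.* Finite groups are trivially semistable, so let $G$ be as above and let $n_0$ be the bound in Lemma 13. Call an edge of $X$ *bad* if it lies under $\delta A$. There are at most $n_0$ bad edges. We show that they lie within a uniform distance of $C$.

Let $g$ be an endpoint of a bad edge. Let $B_R$ be the $R$-ball about $g$, and let $\widehat B_R$ be its union with the finite components of its complement. As $X$ is one-ended, there are radii $1=R_0<R_1<\cdots$, independent of $g$, with the following property. The ball $B_{R_{i+1}}$ contains $\widehat B_{R_i}$, and all vertices outside $\widehat B_{R_i}$ but adjacent to it lie in one component $\kappa_i$ of $B_{R_{i+1}}-\widehat B_{R_i}$.

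The graphs $\kappa_i$ are disjoint, so some $\kappa_i$ with $i\le n_0$ contains no bad edge. Over this $\kappa_i$, the set $A$ is either empty or the image of a section.

Suppose $g$ is so distant from $C$ that, by (1), $Y$ is trivial over $B_{R_{n_0+1}}$. Replace the part of $A$ over $\widehat B_{R_i}$ by the empty set or by the extension of that section, accordingly. The new set is admissible and has smaller coboundary, a contradiction.

So all bad edges lie in a uniform finite set $D$, which we may choose with $X-D$ connected. Over $X-D$, the set $A$ is the image of a section equal to $s$ far out. Thus $X$ is tame, and Lemma 5(b) completes the proof. ∎
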